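\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{exm}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\C}{\mathcal C}
\newcommand{\per}{\operatorname{per}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Triv}{\operatorname{Triv}}
\newcommand{\bg}{\mathbf g}
\numberwithin{equation}{section}

\title[Undecidability of derived equivalence]
{Relative tilting, holonomy and the undecidability of derived equivalence}
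\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{16E35, 16G20, 18G80, 03D35, 20F10}
\keywords{derived equivalence, relative tilting, decision problem,
Schurian algebra, fundamental group, locally indicable group}

\begin{document}

\begin{abstract}
We prove that no algorithm decides whether two finite-dimensional
algebras are derived equivalent. This holds over every field, already
for Schurian algebras with acyclic quiver, structure constants $0$
and $1$, and global dimension at most $14$. It also holds for symmetric
algebras. From a finite group presentation we compute two algebras
which are derived equivalent over all fields if the group is trivial,
and over no field otherwise. The equivalences are composites of
relative tilts of a layered category, and these tilts act on the
holonomy of the layers by Hurwitz moves. The obstruction is a derived
invariant of connected algebras: the class of locally indicable groups
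by which the algebra has a connected grading.
\end{abstract}

\maketitle

\section{Introduction}

This paper rests on a construction and an invariant. The construction
tilts the base of a layered linear category and carries the layers
along. When the base has loops, such a tilt changes the holonomy of the
layers in a controlled way. The invariant recovers the group generated
by the holonomy from the derived category. Together they reduce the
triviality problem for finitely presented groups to the problem of
deciding whether two finite-dimensional algebras are derived equivalent.

Rickard's theorem \cite{Rickard} characterizes derived equivalence by
the existence of a tilting complex, but does not bound the size of that
complex. Complete invariants exist for particular classes, such as
gentle algebras \cite{LP,APS}. In general no decision procedure has
been known, as Ladkani pointed out even for incidence algebras
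\cite{Ladkani}. To our knowledge, no class of finite-dimensional
algebras had been shown to admit none.

The construction resembles Pan's relative interval tilting
\cite[Theorem~3.9]{Pan}. There a tilt in the direction of a base poset
acts on layers which are arbitrary linear categories, and it trades
nonzero composites for zero composites. Pan also removes Serre twists
from the layers of a chain by applying a different autoequivalence to
each layer \cite[Theorem~5.2]{Pan}. We use analogous operations over a base
with loops, where the twists can be moved but not removed.

\begin{theorem}[Theorem~\ref{thm:relative}]
Let $B$ be a finite linear category graded by a group $F$, and let $F$
act on a dg category $\C$. The perfect category of the twisted product
$B\ltimes\C$ is unchanged by graded tilts of $B$. Every compatible
choice of tilting subcategories of $\C$, one for each object of $B$,
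gives a tilting subcategory of it.
\end{theorem}

This is a formal statement, close to Asashiba's gluing of derived
equivalences \cite{Asashiba}. Its use depends on a base with many
graded tilts. We take a chain of zigzag cycles with zero relations at
the junctions. Reflections along one cycle return to the same category
after finitely many steps, but with a different grading
(Proposition~\ref{prop:twist}). In the surface model of gentle algebras
\cite{HKK,LP} this corresponds to a Dehn twist. The proofs below use
only the quiver.

The invariant is independent of this construction. A group is
\emph{locally indicable} if each of its nontrivial finitely generated
subgroups maps onto $\Z$.

\begin{theorem}[Proposition~\ref{prop:gradable} and
Theorem~\ref{thm:transfer}]
Let $A$ be a finite linear category over an algebraically closed field,
graded by a locally indicable group $\Gamma$. Every perfect complex $T$
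with $\Hom(T,T[1])=0$ admits a $\Gamma$-grading. If the grading of $A$
is connected, then every finite linear category derived equivalent to
$A$ has a connected $\Gamma$-grading.
\end{theorem}

The transfer of $\Z$-gradings is due to Rouquier \cite{Rouquier}; see
also \cite{HS}. Le Meur treated Galois coverings of piecewise
hereditary algebras \cite{LeMeur}. We pass from $\Z$ to $\Gamma$ by a
tower of infinite cyclic coverings, a device borrowed from Howie
\cite{Howie}.

A \emph{table} is a directed category in which all morphism spaces have
dimension at most one and all structure constants are $0$ or $1$. It is
a finite combinatorial object, and it defines a Schurian algebra with
acyclic quiver over every field.

\begin{theorem}[Theorem~\ref{thm:main}]
There is an algorithm which turns a finite presentation of a group $G$
into two tables $A,A'$ of global dimension at most $14$, with the
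following properties. If $G$ is trivial, then $A$ and $A'$ are derived
equivalent over every field. Otherwise they are derived equivalent over
no field.
\end{theorem}

\begin{corollary}[Corollaries~\ref{cor:undecidable}
and~\ref{cor:symmetric}]
Over any field, derived equivalence of finite-dimensional algebras is
undecidable. It is undecidable for tables, and for symmetric algebras
with structure constants $0$ and $1$.
\end{corollary}

Over a finite field it follows that no computable function bounds the
size of the smallest tilting complex between two derived equivalent
algebras (Corollary~\ref{cor:bound}). Our tables have zero relations,
so the case of incidence algebras of posets is not settled here.

The group theory is classical. We use Mihailova's fibre products in the
way Miller used them for generation and isomorphism problems
\cite{Miller}, and Liberman and Teicher for Hurwitz equivalence
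\cite{LT}. Related undecidability results are known for Liouville
manifolds \cite{Seidel} and for semifree dg algebras \cite{MR}. Such dg
algebras are infinite-dimensional, and quasi-isomorphism is already
undecidable for them. Here the algebras themselves can be compared by a
finite search over a finite field, and only the derived problem is
undecidable.

Section~\ref{sec:prelim} collects conventions, and
Section~\ref{sec:relative} contains the relative tilting theorem.
Section~\ref{sec:cycles} constructs the tilts of the base, and
Section~\ref{sec:gradings} the invariant. The two are combined in
Section~\ref{sec:main}. Section~\ref{sec:examples} gives examples.

\section{Preliminaries and conventions}\label{sec:prelim}

\subsection{Finite linear categories and tables}

Let $\kk$ be a field. A \emph{finite linear category} has finitely many
pairwise non-isomorphic objects, finite-dimensional morphism spaces and
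local endomorphism algebras. It amounts to a basic finite-dimensional
algebra with a complete set of primitive idempotents. We write $\per A$
for the perfect category of a linear or dg category $A$, and identify
each object of $A$ with its representable right module. A \emph{tilting
subcategory} is a finite linear full subcategory which generates
$\per A$ as a thick subcategory and has no morphisms in nonzero
degrees. All equivalences are $\kk$-linear.

A finite linear category is a \emph{table} if its morphism spaces have
dimension at most one, its objects can be ordered so that no nonzero
morphism goes backwards, and it is given with a basis in which every
composite of basis morphisms is a basis morphism or zero. The list of
basis morphisms and nonzero composites defines the table over all
fields at once.

\subsection{Gradings and coverings}

A \emph{grading} of $A$ by a group $\Gamma$ is a decomposition
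$\Hom(x,y)=\bigoplus_\gamma\Hom(x,y)_\gamma$ such that a morphism of
degree $\gamma$ followed by one of degree $\gamma'$ has degree
$\gamma\gamma'$. A \emph{walk} is a sequence of nonzero homogeneous
morphisms, each traversed forwards or backwards. Its degree is the
product, from left to right, of the corresponding degrees or their
inverses. The grading is \emph{connected} if $A$ is connected and the
closed walks at one object have all possible degrees. To \emph{regrade}
by elements $\gamma_x$ is to give $\Hom(x,y)_\gamma$ the degree
$\gamma_x\gamma\gamma_y^{-1}$.

The \emph{covering} $\widetilde A$ has objects $(x,\gamma)$ and
\[
 \Hom\bigl((x,\gamma),(y,\gamma')\bigr)=\Hom(x,y)_{\gamma^{-1}\gamma'}.
\]
The group $\Gamma$ acts on it by left translation, and it is connected
exactly when the grading is. A \emph{graded complex} is a bounded
complex of finite sums of objects of $\widetilde A$. In other words,
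its summands $x_j$ carry labels $\gamma_j$, and its differential has
degree $1\in\Gamma$ after regrading by these labels. The Hom complex
over $A$ between graded complexes is $\Gamma$-graded, and
\begin{equation}\label{eq:cover}
 \Hom_{\per\widetilde A}(\gamma X,\gamma'Y[i])
 =\Hom_{\per A}(X,Y[i])_{\gamma^{-1}\gamma'}.
\end{equation}
A tilting subcategory is \emph{graded} if it consists of graded
complexes. It is then a $\Gamma$-graded category.

\begin{lemma}\label{lem:generate}
The translates of the objects of a graded tilting subcategory generate
$\per\widetilde A$.
\end{lemma}

\begin{proof}
A complex $M$ of $\widetilde A$-modules is a complex of graded
$A$-modules, and
$\Hom_A(X,M[i])=\bigoplus_\gamma\Hom_{\widetilde A}(\gamma X,M[i])$.
If $M$ is orthogonal to all the translates, it is therefore acyclic.
So the translates are compact generators, and
\cite[Section~5.3]{Keller} applies.
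\end{proof}

\subsection{The fundamental group of a table}

For a connected table $A$, let $\Pi(A)$ be the groupoid generated by
the basis morphisms, with one relation for each nonzero composite of
two of them. Write $\pi(A)$ for its vertex group. Since one-dimensional
spaces are homogeneous, a $\Gamma$-grading of $A$ is the same as a
functor from $\Pi(A)$ to $\Gamma$. Hence
\begin{equation}\label{eq:universal}
 A\text{ has a connected $\Gamma$-grading}
 \iff\Gamma\text{ is a quotient of }\pi(A).
\end{equation}
If $A$ is given by a quiver with zero relations, then $\pi(A)$ is the
fundamental group of the underlying graph. Moreover
$\Pi(A\otimes A')=\Pi(A)\times\Pi(A')$. Indeed, $f\otimes f'$ is the
composite of $f\otimes1$ and $1\otimes f'$ in either order, and a
composite is nonzero exactly when both of its components are.

\subsection{Standard tilting inputs}

\begin{proposition}\label{prop:inputs}
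\begin{enumerate}
\item If $A'$ is a tilting subcategory of $\per A$, its inclusion
extends to an equivalence $\per A'\to\per A$ induced by a complex of
bimodules. Two finite linear categories are derived equivalent exactly
when one is isomorphic to a tilting subcategory of the perfect category
of the other.
\item Let $\Theta_1,\Theta_2$ be autoequivalences of $\per C$ induced
by complexes of bimodules. There is a dg enhancement of $\per C$ with a
strict action of the free group on $t_1,t_2$ in which $t_i$ induces
$\Theta_i$.
\end{enumerate}
\end{proposition}

Part (1) is derived Morita theory \cite{Rickard,Keller}. In (2), each
$\Theta_i$ is an automorphism of the standard enhancement in the
$\infty$-category of dg categories \cite{Toen}. The two automorphisms
define a functor on a wedge of two circles, which is the classifying
space of the free group. Such a functor is equivalent to a strict
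diagram by \cite[Proposition~1.3.4.25]{Lurie}, applied to the
combinatorial model structure of \cite{Tabuada}.

\section{A relative tilting theorem with holonomy}\label{sec:relative}

\begin{definition}
Let $B$ be an $F$-graded dg category, and let $F$ act strictly on a dg
category $\C$. The \emph{twisted product} $B\ltimes\C$ has objects
$(b,X)$ with $b\in B$ and $X\in\C$, and morphism complexes
\begin{equation}\label{eq:twisted}
 \Hom\bigl((b,X),(b',X')\bigr)
 =\bigoplus_{\gamma\in F}B(b,b')_\gamma\otimes\C(X,\gamma X').
\end{equation}
If $f$ has degree $\gamma$, then $f\otimes u$ followed by
$f'\otimes u'$ is $f'f\otimes\gamma(u')u$, with the Koszul sign.
\end{definition}

\begin{theorem}\label{thm:relative}
Let $B$ be an $F$-graded finite linear category.
\begin{enumerate}
\item For every graded tilting subcategory $B'\subseteq\per B$,
\[
 \per(B'\ltimes\C)\simeq\per(B\ltimes\C).
\]
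\item For each $b\in B$, let $L_b$ be a tilting subcategory of
$\per\C$ whose objects lie in $\C$. Suppose that
$\Hom(L_b,\gamma L_{b'}[i])=0$ for $i\ne0$ whenever
$B(b,b')_\gamma\ne0$. Then the objects $(b,X)$ with $X\in L_b$ form a
tilting subcategory of $\per(B\ltimes\C)$.
\end{enumerate}
\end{theorem}

In (2) we shall only need the case where $B$ is a table. The objects
$(b,X)$ are then visibly indecomposable and pairwise non-isomorphic. In
general one passes to their distinct indecomposable summands.

\begin{proof}
Let $\mathcal P$ be the $F$-graded dg category of graded complexes over
$B$. For fixed $X$, the assignment $P\mapsto(P,X)$ is a dg functor from
complexes over $\widetilde B$ to $\mathcal P\ltimes\C$. It therefore
preserves shifts, cones and direct summands. The identity of the
underlying complex of $P$ gives an isomorphism
$(\gamma P,\gamma X)\cong(P,X)$. By Lemma~\ref{lem:generate}, the
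objects $(P,X)$ with $P\in B'$ and $X\in\C$ generate
$\per(\mathcal P\ltimes\C)$.

The full dg subcategory of $\mathcal P$ on $B'$ has cohomology in
degree zero only. Truncation connects it to $B'$ by quasi-isomorphisms
which preserve the $F$-grading. They induce quasi-isomorphisms of
twisted products, so
$\per(B'\ltimes\C)\simeq\per(\mathcal P\ltimes\C)$. The same holds with
$B$ in place of $B'$, which proves (1).

For (2), rigidity follows from \eqref{eq:twisted}. Since
$X\mapsto(b,X)$ is a dg functor and $L_b$ generates $\per\C$, the layer
over $b$ generates every object $(b,X)$.
\end{proof}

\begin{remark}
Regrading is the case of (1) in which $B'$ consists of stalk complexes.
Over a tree it makes every degree trivial, and the twisted product
becomes a tensor product. This is the untwisting of layers used in
\cite[Theorem~5.2]{Pan}. Over a general base, what remains is the
action of the degrees of closed walks. We call it the \emph{holonomy}.
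\end{remark}

\section{Reflections along a cycle}\label{sec:cycles}

\subsection{Hooked cycles}

Let $\Lambda$ be a connected table given by a quiver with zero
relations of length two.

\begin{definition}
A \emph{hooked cycle} of length $2p$, with $p\geq3$, is a full
subquiver with vertices $z_t$, $t\in\Z/2p$, which is a cycle with
alternating orientation. Every other arrow meeting it must be of one of
two kinds.
\begin{itemize}
\item An \emph{incoming hook} on a cycle arrow $\alpha$ goes from a
source $u$ of the whole quiver to the start of $\alpha$. Its composite
with $\alpha$ is nonzero, and its composite with the other cycle arrow
at that vertex is zero.
\item An \emph{outgoing hook} on $\alpha$ goes from the end of $\alpha$
to a sink $w$ of the whole quiver, with the dual conditions.
\end{itemize}
We require that the outer ends $u,w$ of the hooks are distinct, and
that no cycle arrow carries two hooks. The \emph{foot} of a hook is its
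vertex on the cycle. An arrow $z_t\to z_{t+1}$, and a hook on it, is
\emph{positive}. The others are \emph{negative}.
\end{definition}

Thus a nonzero path of length at least two which meets the cycle
consists of a hook and the arrow carrying it.

Let $v=z_t$ be a sink of the cycle, with arrows
$\alpha\colon z_{t-1}\to v$ and $\beta\colon z_{t+1}\to v$. Form the
homotopy pullback
\begin{equation}\label{eq:pullback}
 v'=\bigl[z_{t-1}\oplus z_{t+1}\xrightarrow{(\alpha,-\beta)}v\bigr],
\end{equation}
in degrees $0$ and $1$. The \emph{reflection} $\Lambda'\subseteq
\per\Lambda$ is obtained by replacing every sink $v$ of the cycle by
$v'$. Without hooks this is the reflection of \cite{BGP}. With one of
the two neighbours omitted and an outgoing hook present, it is the
three-object tilt of \cite[Example~3.13]{Pan}.

\begin{proposition}\label{prop:reflection}
\begin{enumerate}
\item The category $\Lambda'$ is a tilting subcategory, and is again a
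table with a hooked cycle. The cycle is reversed, each positive hook
moves by $-1$, and each negative hook moves by $+1$. Hooks keep their
signs, and the rest of the quiver is unchanged.
\item For $x'\in\Lambda'$ and $x\in\Lambda$, the space $\Hom(x',x[i])$
is zero if $i\ne0$, and has dimension at most one if $i=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $x\in\Lambda$, the morphisms from $v'$ to shifts of $x$ are
computed by
\[
 \Hom(v,x)\longrightarrow\Hom(z_{t-1},x)\oplus\Hom(z_{t+1},x),
\]
in degrees $-1$ and $0$. The first term is nonzero only if $x=v$, or if
$x$ is the end of a hook on $\alpha$ or $\beta$. In each case the map is
injective. Its cokernel is one-dimensional when $x$ is one of $v$,
$z_{t\pm1}$, $z_{t\pm2}$, or the end of an outgoing hook on
$z_{t\pm1}\to z_{t\pm2}$. It is zero otherwise. This proves (2).

In the other direction we use
\[
 \Hom(x,z_{t-1})\oplus\Hom(x,z_{t+1})\longrightarrow\Hom(x,v),
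\]
in degrees $0$ and $1$. For $x\in\Lambda$ with $x\ne v$, this map is
surjective. Its kernel is one-dimensional if $x$ is the start of an
incoming hook on $z_{t\pm1}\to z_{t\pm2}$, and is zero otherwise. For
$x=z_s'$, the first computation shows that the map is a surjection
$\kk^2\to\kk$ if $s=t$, an isomorphism $\kk\to\kk$ if $s=t\pm2$, and
$0\to0$ otherwise. Hence $\Lambda'$ is rigid. It generates because of
\eqref{eq:pullback}.

The new cycle arrows are the projections $z_t'\to z_{t\pm1}$. Consider
the positive arrow $z_{t+1}\to z_{t+2}$. An incoming hook
$u\to z_{t+1}$ on it lifts to $u\to z_t'$. The composite of the lift
with the projection to $z_{t+1}$ is the old hook, and its composite
with the other projection is zero. An outgoing hook $z_{t+2}\to w$
gives a morphism $z_{t+1}\to w$. Its composite with $z_t'\to z_{t+1}$
is nonzero, while $\Hom(z'_{t+2},w)=0$. In both cases we get a hook on
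the positive arrow $z_t'\to z_{t+1}$. Negative hooks are symmetric.
These paths account for all the morphisms in $\Lambda'$ which involve
the cycle. Hooks of equal sign move in parallel, so no arrow acquires
two hooks.
\end{proof}

Define the \emph{sliding map} from the underlying graph of $\Lambda'$
to that of $\Lambda$ as follows. It sends $v'$ to $v$, and is the
identity on the unoriented cycle and on all edges not meeting the
cycle. It sends a new hook to the old hook, extended by the edge
between the old and the new foot. This is a homotopy equivalence.

Suppose that $\Lambda$ is graded. Label the summands $z_{t-1}$,
$z_{t+1}$, $v$ of $v'$ by $(\deg\alpha)^{-1}$, $(\deg\beta)^{-1}$, $1$.
Then $\Lambda'$ is a graded tilting subcategory. By the description of
its arrows, \emph{the degree of each arrow of $\Lambda'$ is the degree
of its image under the sliding map}.

\subsection{The two-layer category}

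Let $W(\Lambda',\Lambda)$ consist of disjoint copies of $\Lambda'$ and
$\Lambda$, together with the spaces $\Hom(x',x)$ from the first copy to
the second.

\begin{lemma}\label{lem:cylinder}
The category $W=W(\Lambda',\Lambda)$ is a table, independent of $\kk$.
Both maps $\pi(\Lambda')\to\pi(W)\leftarrow\pi(\Lambda)$ are
isomorphisms. The resulting map $\pi(\Lambda')\to\pi(\Lambda)$ is
induced by the sliding map.
\end{lemma}

\begin{proof}
By the preceding proof, $W$ is generated by the arrows of $\Lambda'$
and $\Lambda$, and by the identities joining the two copies of each
common object. Any two nonzero composites of these generators with the
same ends are equal. For the two routes from $v'$ to $v$, this follows
from the sign in \eqref{eq:pullback}. Thus $W$ is a table.

In $\Pi(W)$, contract the joining identities and the morphisms
$v'\to v$. An arrow of $\Lambda'$ between common objects becomes a path
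of $\Lambda$. The projections from $v'$ become $\alpha^{-1}$ and
$\beta^{-1}$. A new incoming hook is determined by its nonzero
composite with a projection. So every arrow of $\Lambda'$ becomes its
image under the sliding map, and $\pi(\Lambda)\to\pi(W)$ is surjective.
It is injective, because the universal $\pi(\Lambda)$-grading of
$\Lambda$ extends to $W$ and gives a retraction. The remaining claims
follow, since the sliding map is a homotopy equivalence.
\end{proof}

\subsection{Chains of cycles}

For $n\geq2$ and $p\geq3$, take alternating cycles $Z_1,\dots,Z_n$ with
vertices $z^i_t$, $t\in\Z/2p$, whose sources have even $t$. Identify
$z^i_3$ with $z^{i+1}_0$ for $i<n$, and call this vertex a
\emph{junction}. Of the four paths of length two through it, keep
\[
 z^i_2\to z^i_3\to z^{i+1}_1,\qquad z^i_4\to z^i_3\to z^{i+1}_{-1},
\]
and set the other two equal to zero. This defines a table $B_{n,p}$.

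Each $Z_i$ is a hooked cycle. If $i>1$, it has a positive and a
negative incoming hook at $z^i_0$. If $i<n$, it has a positive and a
negative outgoing hook at $z_3^i$. Let $F_n$ be free on
$x_1,\dots,x_n$. Give the arrow $z^i_4\to z^i_3$ degree $x_i$, and all
other arrows degree $1$. This identifies $\pi(B_{n,p})$ with $F_n$.

Let $\theta_i$ be the automorphism of $F_n$ with
\begin{equation}\label{eq:theta}
 \theta_i(x_{i-1})=x_{i-1}x_i^{-1},\qquad
 \theta_i(x_{i+1})=x_ix_{i+1},
\end{equation}
which fixes the other generators. A formula is omitted when its index
is out of range.

\begin{proposition}\label{prop:twist}
After $p$ reflections along $Z_i$ and a regrading, we obtain a graded
tilting subcategory isomorphic to the table $B_{n,p}$, with every
degree $\gamma$ replaced by $\theta_i(\gamma)$.
\end{proposition}

\begin{proof}
The hooks have moved by $-p$ or $p$, and these agree modulo $2p$. So
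$z^i_t\mapsto z^i_{t-p}$, extended by the identity off the cycle,
identifies the original table with the final one. Regrade $z^i_t$ by
the degree of the walk from $t$ down to $t-p$. The cycle arrows and the
positive hooks then have their original degrees.

The negative incoming hook is followed by the walk from $0$ up to $p$,
and then from $-p$ up to $0$. This is one increasing turn, of degree
$x_i^{-1}$. The hook is the arrow $z_4^{i-1}\to z_3^{i-1}$, whose
degree thus becomes $x_{i-1}x_i^{-1}$. In the same way, the negative
outgoing hook $z_0^{i+1}\to z_{-1}^{i+1}$ is preceded by one decreasing
turn, and acquires degree $x_i$. Regrading
$z^{i+1}_{-1},z^{i+1}_{-2},\dots,z^{i+1}_4$ by $x_i$ moves this factor
to the arrow $z^{i+1}_4\to z^{i+1}_3$, whose degree becomes
$x_ix_{i+1}$.
\end{proof}

\section{Locally indicable gradings}\label{sec:gradings}

In this section $\kk$ is algebraically closed, except in
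Corollary~\ref{cor:pi}.

\subsection{Grading a rigid complex}

The first lemma is the known case of $\Z$-gradings; compare
\cite{HS,Rouquier}. We prove it in the form needed, in every
characteristic.

\begin{lemma}\label{lem:Z}
Let $E=\bigoplus E^i$ be a finite-dimensional graded algebra with a
second $\Z$-grading, called weight. Let $(e_j)$ be a complete set of
primitive orthogonal idempotents of $E^0$, of weight zero. Suppose that
$d\in E^1$ satisfies $d^2=0$ and $H^1(E,[d,-])=0$. Then there are
$u\in(E^0)^\times$ and integers $n_j$ such that each $e_ludu^{-1}e_j$
has weight $n_l-n_j$.
\end{lemma}

\begin{proof}
The group $U=(E^0)^\times$ acts on the scheme of square-zero elements
of $E^1$. The tangent space at $d$ is the space of cocycles, and the
tangent space to the orbit contains the coboundaries. So the orbit of
$d$ is open. The weights define an action of $\Gm$ which normalizes
$U$. The elements $t$ with $t\cdot d\in U\cdot d$ form an open subgroup
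of $\Gm$, hence all of it.

Thus the stabilizer of $d$ in $U\rtimes\Gm$ maps onto $\Gm$, and so
does a maximal torus of it. Choose a cocharacter of the stabilizer
which projects to $t\mapsto t^m$ with $m>0$. The product of
$\{\sum c_je_j:c_j\in\kk^\times\}$ with $\Gm$ is a maximal torus of
$U\rtimes\Gm$. Since it contains $\Gm$, the cocharacter is conjugate
into it by some $u\in U$. Hence there are integers $m_j$ such that
every weight $w$ occurring in $e_ludu^{-1}e_j$ satisfies $mw=m_l-m_j$.
Put $n_j=\lfloor m_j/m\rfloor$.
\end{proof}

\begin{proposition}\label{prop:gradable}
Let $A$ be a finite linear category graded by a locally indicable group
$\Gamma$. Every $T\in\per A$ with $\Hom(T,T[1])=0$ is isomorphic to a
graded complex.
\end{proposition}

\begin{proof}
Write $T=(\bigoplus_jx_j,d)$ and $E=\bigoplus_{j,l}\Hom(x_j,x_l)$, with
its cohomological grading. A choice of labels $\gamma_j$ makes $E$ a
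$\Gamma$-graded algebra. For a subgroup $\Delta$, let $E_\Delta$ be the
sum of the components with degree in $\Delta$. It is a subalgebra, and
a direct summand of $E$ as an $E_\Delta$-bimodule.

Consider all choices of labels, of a subgroup $\Delta$, and of an
$(E^0)^\times$-conjugate of $d$ lying in $E_\Delta$. There is at least
one, with $\Delta=\Gamma$. Take one for which $\dim E_\Delta$ is
minimal, and rename the conjugate $d$.

Form a graph on the indices $j$, with an edge for each element of a
homogeneous basis of each $e_lE_\Delta e_j$. Multiplying the labels on
the left by elements of $\Delta$ does not change $E_\Delta$. We may
therefore assume that the edges of a spanning forest have degree $1$.
We may also shrink $\Delta$ to the subgroup generated by the degrees of
the edges. Now $\Delta$ is generated by the degrees of finitely many
closed walks. If $\Delta=1$, then $T$ is graded.

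Otherwise choose a surjection $\chi\colon\Delta\to\Z$. It defines
weights on $E_\Delta$. The space $H^1(E_\Delta,[d,-])$ is a summand of
$\Hom(T,T[1])$, so it vanishes and Lemma~\ref{lem:Z} gives $u$ and
$(n_j)$. Replace $\gamma_j$ by $\delta_j\gamma_j$, where
$\delta_j\in\Delta$ and $\chi(\delta_j)=n_j$. Then
$udu^{-1}\in E_{\ker\chi}$. Some closed walk has nonzero weight, and
relabelling does not change its weight. Hence
$E_{\ker\chi}\ne E_\Delta$, which contradicts minimality.
\end{proof}

\subsection{Derived invariance}

\begin{theorem}\label{thm:transfer}
Let $A,A'$ be derived equivalent finite linear categories, and let
$\Gamma$ be locally indicable. If $A$ has a connected $\Gamma$-grading,
then so does $A'$.
\end{theorem}

\begin{proof}
By Propositions~\ref{prop:inputs}(1) and~\ref{prop:gradable}, we may
regard $A'$ as a graded tilting subcategory of $\per A$. It is a
connected category, since $\per A$ is indecomposable. Regrade it along
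a spanning tree, so that all degrees lie in the subgroup $\Delta$ of
degrees of closed walks at one object.

By \eqref{eq:cover}, translates of $A'$ by elements of different cosets
$\gamma\Delta$ are orthogonal in all degrees. By
Lemma~\ref{lem:generate}, $\per\widetilde A$ is therefore a direct sum
of nonzero subcategories indexed by $\Gamma/\Delta$. Each object of
$\widetilde A$ is indecomposable, so it lies in one summand. As
$\widetilde A$ is connected, all of its objects lie in the same
summand. They generate, and thus $\Delta=\Gamma$.
\end{proof}

\begin{corollary}\label{cor:pi}
Let $A,A'$ be connected tables whose fundamental groups are locally
indicable and residually finite. If $A$ and $A'$ are derived equivalent
over some field, then $\pi(A)\cong\pi(A')$.
\end{corollary}

\begin{proof}
A tilting complex remains tilting after extension of scalars, so we may
take the field algebraically closed. By Theorem~\ref{thm:transfer} and
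\eqref{eq:universal}, each of the two groups is a quotient of the
other. A finitely generated residually finite group is Hopfian, so both
surjections are isomorphisms.
\end{proof}

\section{Holonomy, fibre products, and undecidability}\label{sec:main}

\subsection{Tables with prescribed holonomy}

We use chains of cycles for the layers as well as for the base. Put
$C=B_{2,3}$ and $N=\pi(C)$, a free group of rank two. For $i=1,2$, the
reflections along $Z_i$ give tilting subcategories
\begin{equation}\label{eq:steps}
 C=C_i^0,\ C_i^1,\ C_i^2,\ C_i^3\ \subseteq\per C.
\end{equation}
The isomorphism $C\cong C_i^3$ of Proposition~\ref{prop:twist} extends
to an autoequivalence $\Theta_i$ of $\per C$. Let $\Phi$ be the free
group on $t_1,t_2$, acting on an enhancement $\C_0$ as in
Proposition~\ref{prop:inputs}(2). We identify $C_i^3$ with $t_iC$. Put
\[
 \C=\C_0\otimes\C_0,\qquad H=\Phi\times\Phi,\qquad L=C\otimes C.
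\]
Then $H$ acts on $\C$, and $L$ is a tilting subcategory of $\per\C$.
Sending $t_i$ to $\theta_i$ in each factor defines a homomorphism
$\vartheta\colon H\to\Out(N\times N)$.

Let $h\in H$ be given by a pair of words. Concatenate translates of the
sequences \eqref{eq:steps} and of their reversals, first in one tensor
factor and then in the other. This gives a sequence of tilting
subcategories from $L$ to $hL$, which we call a \emph{gallery}. Of any
two consecutive terms, one arises from the other by a reflection in one
factor.

Now let $\bg=(g_1,\dots,g_n)\in H^n$. Define $\rho\colon F_n\to H$ by
\[
 \rho(x_1\cdots x_j)=g_j\qquad(1\leq j\leq n),
\]
and let $F_n$ act on $\C$ through $\rho$. Choose a gallery for each
$\rho(x_i)$, and choose $p\geq3$ such that $2p-5$ is at least twice the
number of steps in each gallery.

Assign the layer $L$ to $z^i_0,z^i_1,z^i_2,z^i_3$. Along the remaining
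vertices $z^i_{-1},z^i_{-2},\dots,z^i_4$, place the gallery from $L$ to
$\rho(x_i)L$, with repetitions. The $2p-5$ arrows on this segment
alternate in direction. So we can arrange that the layer at the start
of each of them is either equal to the layer at its end, or is a
reflection of that layer. Let $A_p(\bg)$ be the full subcategory of
$H^0(B_{n,p}\ltimes\C)$ on these layers.

\begin{proposition}\label{prop:algebra}
\begin{enumerate}
\item There is an equivalence
$\per A_p(\bg)\simeq\per(B_{n,p}\ltimes\C)$.
\item The category $A_p(\bg)$ is a connected table of global dimension
at most $14$. The table is independent of $\kk$, and is computable from
$p$ and words for $\bg$.
\item There is an exact sequence
\begin{equation}\label{eq:extension}
 1\longrightarrow N\times N\longrightarrow\pi(A_p(\bg))
 \longrightarrow F_n\longrightarrow1
\end{equation}
whose outer action is $\vartheta\rho$.
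\end{enumerate}
\end{proposition}

\begin{proof}
For an arrow $b\to b'$ of degree $\gamma$, either
$L_b=\rho(\gamma)L_{b'}$ or $L_b$ is a reflection of
$\rho(\gamma)L_{b'}$. The first case holds for all arrows at a
junction, and hence for all nonzero paths of length two. So
Proposition~\ref{prop:reflection}(2) verifies the hypothesis of
Theorem~\ref{thm:relative}(2), which proves (1).

Over an arrow of the base, $A_p(\bg)$ is either the tensor product of a
layer with a chain of two objects, or the tensor product of some
$W(C_i^{j+1},C_i^j)$ with $C$. Over a nonzero path of length two, it is
the tensor product of $L$ with a chain of three objects. Every nonzero
composite lies in one of these pieces. By Lemma~\ref{lem:cylinder},
they come from a fixed finite list of tables. They are matched along
their layers by the identity or by the isomorphisms $C\cong C_i^3$,
which preserve bases. Thus $A_p(\bg)$ is a computable table.

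A cycle of $C$ has only incoming or only outgoing hooks. Hence the
quivers of the $C_i^j$ have no paths of length three, and each layer
has global dimension at most $4$. The sources, junctions and sinks of
the base divide $A_p(\bg)$ into three triangular blocks, each a product
of layers. The global dimension of a triangular matrix algebra with two
blocks exceeds the sum of theirs by at most one. This gives the bound
$3\cdot4+2$ and proves (2).

By the product formula for $\Pi$, the pieces over paths of length two
add no generators or relations to those over arrows. By van Kampen's
theorem, $\pi(A_p(\bg))$ is thus the fundamental group of a graph of
groups over the base quiver. By Lemma~\ref{lem:cylinder}, all its
groups are isomorphic to $N\times N$ and all its maps are isomorphisms.
This gives \eqref{eq:extension}. Transport along \eqref{eq:steps}, from
$C_i^3\cong C$ back to $C$, is the composite of three sliding maps. It
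is $\theta_i$ by Proposition~\ref{prop:twist}. Transport along the
gallery for $h$ is therefore $\vartheta(h)$, which proves (3).
\end{proof}

\subsection{Hurwitz moves}

Call two tuples \emph{equivalent} if they are connected by the moves
\begin{equation}\label{eq:move}
 (g,g')\longleftrightarrow(gg'^{-1}g,\,g)
\end{equation}
on adjacent entries.

\begin{proposition}\label{prop:moves}
Let $\bg$ and $\bg'$ be equivalent, and let $p$ be large enough to
define $A_p(\bg)$ and $A_p(\bg')$. Then these tables are derived
equivalent over every field.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:twist} and Theorem~\ref{thm:relative}(1),
replacing $\rho$ by $\rho\theta_i$ does not change
$\per(B_{n,p}\ltimes\C)$. For $2\leq i\leq n$, formula
\eqref{eq:theta} shows that this is the move \eqref{eq:move} on
$(g_{i-1},g_i)$. Now use Proposition~\ref{prop:algebra}(1) at both
ends.
\end{proof}

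The twisted product is defined for every tuple and every $p\geq3$. So
the intermediate tuples may be arbitrarily long compared with $p$. This
is what allows us to choose $p$ without knowing the moves.

\begin{lemma}\label{lem:pairs}
Let $k_1,\dots,k_m$ generate $K\leq H$. Suppose that a tuple contains
an adjacent pair $(1,1)$, and that its other entries include $1$, all
$k_a$, and all $k_ak_b$. For every $c\in[K,K]$, replacing the pair by
$(c,c)$ gives an equivalent tuple.
\end{lemma}

\begin{proof}
Two moves give each of the equivalences
\[
 (h,h,g)\sim(g,h,h)\sim(gh^{-1}g,\,gh^{-1}g,\,g).
\]
By the first, a pair $(h,h)$ can be carried next to any other entry $g$
and back. By the second, $h$ can be replaced on the way by
$r_g(h)=gh^{-1}g$. Let $\mathcal G$ be the group of permutations of $H$
generated by the $r_g$, where $g$ runs through the other entries. It
contains $\tau_g=r_gr_1\colon h\mapsto ghg$.

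The elements $c$ for which $R_c\colon h\mapsto hc$ lies in $\mathcal G$
form a subgroup. For $g=k_a$ and $g'=k_b$, we have
\[
 \tau_{gg'}^{-1}\tau_g\tau_{g'}=R_{g'gg'^{-1}g^{-1}},\qquad
 \tau_g^{\mp1}R_c\tau_g^{\pm1}=R_{g^{\pm1}cg^{\mp1}}.
\]
So this subgroup contains the commutators of the generators and is
normalized by $K$. It therefore contains $[K,K]$.
\end{proof}

\subsection{Recovering the holonomy group}

\begin{proposition}\label{prop:recover}
Let $\bg,\bg'\in H^n$ with $n\geq3$, generating subgroups $K,K'$.
\begin{enumerate}
\item The group $\pi(A_p(\bg))$ is locally indicable and residually
finite, and its centre is trivial.
\item If $\pi(A_p(\bg))\cong\pi(A_p(\bg'))$, then
$\vartheta(K)\cong\vartheta(K')$.
\end{enumerate}
\end{proposition}

\begin{proof}
Nonabelian free groups are locally indicable and have trivial centre.
Both properties pass to extensions. The sequence \eqref{eq:extension}
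splits, and a semidirect product of finitely generated residually
finite groups is residually finite, by a theorem of Mal'cev. This
proves (1).

Each factor $N$ is normal in $\pi(A_p(\bg))$ and has two generators.
Under an isomorphism with $\pi(A_p(\bg'))$, it maps to a normal
subgroup of $F_n$ with at most two generators. A nontrivial finitely
generated normal subgroup of $F_n$ has finite index
\cite[Section~I.3]{LS}, and then its rank is at least $n$. So both
images are trivial. The same holds for the inverse isomorphism. Hence
the isomorphism preserves $N\times N$, and it conjugates the image of
one outer action onto the image of the other.
\end{proof}

On the abelianization of $N$, the automorphisms $\theta_1^2$ and
$\theta_2^2$ act by
\[
 \begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad
 \begin{pmatrix}1&0\\-2&1\end{pmatrix}.
\]
These matrices generate a free group of rank two, by Sanov's theorem.
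Consequently, for $d\geq2$, the elements
$s_j=t_1^{2j}t_2^2t_1^{-2j}$ with $1\leq j\leq d$ freely generate a
subgroup $S\leq\Phi$, and $\vartheta$ is injective on $S\times S$.

For a finite presentation $G=\langle s_1,\dots,s_d\mid R\rangle$,
Mihailova's fibre product is
\[
 K_G=\{(u,v)\in S\times S:u=v\text{ in }G\}.
\]
It is generated by the elements $(s_j,s_j)$ and the elements $(r,1)$
with $r\in R$. Indeed, they generate the diagonal and all conjugates of
the $(r,1)$, and $(u,v)=(uv^{-1},1)(v,v)$. The following observation is
standard; compare \cite{Miller}.

\begin{lemma}\label{lem:fibre}
If $K_G\cong S\times S$, then $G$ is trivial.
\end{lemma}

\begin{proof}
Write $K_G=P\times Q$ with $P$ and $Q$ nontrivial. Both projections
$K_G\to S$ are surjective. Under either of them, $P$ and $Q$ map to
commuting normal subgroups of a nonabelian free group, so one of them
maps trivially. The two projections cannot kill the same factor. After
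exchanging names, $P\leq S\times1$ and $Q\leq1\times S$. Surjectivity
now gives $K_G=S\times S$.
\end{proof}

\subsection{The undecidability theorem}

\begin{theorem}\label{thm:main}
There is an algorithm which turns a finite presentation of a group $G$
into two connected tables $A,A'$ of global dimension at most $14$, such
that the following are equivalent.
\begin{enumerate}
\item The group $G$ is trivial.
\item The tables are derived equivalent over every field.
\item The tables are derived equivalent over some field.
\end{enumerate}
\end{theorem}

\begin{proof}
First compute the abelianization of $G$. If it is nontrivial, output
the chains with one and with two objects. Otherwise $G$ is perfect, and
we may assume that $d\geq2$.

Let $k_1,\dots,k_m$ be the above generators of $K_G$, and put
$c_{jl}=([s_j,s_l],1)$ for $j<l$. Start with the list consisting of
$1$, all $k_a$ and all $k_ak_b$. Form $\bg$ by appending one pair
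$(1,1)$ for each $j<l$. Form $\bg'$ by appending the pairs
$(c_{jl},c_{jl})$ instead. Choose $p$ large enough for both tuples, and
output
\[
 A=A_p(\bg),\qquad A'=A_p(\bg').
\]
This is effective by Proposition~\ref{prop:algebra}(2). The tuple $\bg$
generates $K_G$. The tuple $\bg'$ generates the fibre product over the
abelianization of $G$, which is $S\times S$.

If $G$ is trivial, then $K_G=S\times S$ and every $c_{jl}$ lies in
$[K_G,K_G]$. By Lemma~\ref{lem:pairs}, the two tuples are equivalent.
Proposition~\ref{prop:moves} then gives (2), which implies (3).

Assume (3). Corollary~\ref{cor:pi} and
Proposition~\ref{prop:recover}(1) give $\pi(A)\cong\pi(A')$. Since
$\vartheta$ is injective on $S\times S$,
Proposition~\ref{prop:recover}(2) gives $K_G\cong S\times S$. By
Lemma~\ref{lem:fibre}, the group $G$ is trivial.
\end{proof}

By the Adian--Rabin theorem \cite[Section~IV.4]{LS}, no algorithm
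decides whether a finite presentation defines the trivial group.

\begin{corollary}\label{cor:undecidable}
For every field $\kk$, no algorithm decides whether two tables of
global dimension at most $14$ are derived equivalent over $\kk$.
\end{corollary}

\subsection{Symmetric algebras and the size of tilting complexes}

Write $D=\Hom_\kk(-,\kk)$. The trivial extension $\Triv(A)$ has the
objects of $A$ and morphism spaces $A(x,y)\oplus DA(y,x)$. Its algebra
is symmetric. If $A$ is a table, then the basis morphisms $f$ and their
duals $f^*$ form a basis with structure constants $0$ and $1$.

\begin{corollary}\label{cor:symmetric}
For every field $\kk$, no algorithm decides whether the trivial
extensions of two tables are derived equivalent over $\kk$.
\end{corollary}

\begin{proof}
Take $A,A'$ from Theorem~\ref{thm:main}, with $G$ perfect. If $G$ is
trivial, their trivial extensions are derived equivalent by
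\cite[Theorem~3.1]{RickardStable}.

For the converse we determine the gradings of $\Triv(A)$. Its morphism
spaces between distinct objects have dimension at most one, so they are
homogeneous. For a basis morphism $f\colon x\to y$ with $x\ne y$, the
two composites of $f$ and $f^*$ are $1_x^*$ and $1_y^*$. Hence these
are homogeneous as well, and
\[
 \deg f^*=(\deg f)^{-1}\deg1_x^*,\qquad
 \deg1_y^*=(\deg f)^{-1}(\deg1_x^*)(\deg f).
\]
After regrading along a spanning tree of $A$, all $1_x^*$ have the same
degree, and it commutes with every $\deg f$. Conversely, any grading of
$A$ and any element commuting with its degrees define a grading of
$\Triv(A)$. So the groups by which $\Triv(A)$ has a connected grading
are the quotients of $\pi(A)\times\Z$.

If the trivial extensions are derived equivalent, the proof of
Corollary~\ref{cor:pi} now gives
$\pi(A)\times\Z\cong\pi(A')\times\Z$. Dividing by the centres and using
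Proposition~\ref{prop:recover}(1), we get $\pi(A)\cong\pi(A')$. As
before, $G$ is trivial.
\end{proof}

Define the \emph{size} of a bounded complex of projective modules as
its total dimension plus the largest absolute value of a degree in
which it is nonzero.

\begin{corollary}\label{cor:bound}
Let $\kk$ be finite. There is no computable function $\varphi$ such
that any two derived equivalent tables $A,A'$ are related by a tilting
complex of size at most $\varphi(\dim A+\dim A')$.
\end{corollary}

\begin{proof}
There are finitely many complexes of bounded size. For each one we can
test whether it is rigid with endomorphism category $A'$. If so, its
summands form an exceptional collection. Generation can then be tested
by mutating each projective through the collection and checking that
the result is zero. A function $\varphi$ would thus contradict
Corollary~\ref{cor:undecidable}.
\end{proof}

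\section{Examples}\label{sec:examples}

\subsection{The twist of the layer category}

The table $C=B_{2,3}$ has $11$ objects, $12$ arrows and two nonzero
paths of length two, so its dimension is $25$. The cycle $Z_1$ has two
outgoing hooks. Under reflection they move as follows.
\[
\begin{array}{c|cccc}
 &C_1^0&C_1^1&C_1^2&C_1^3\\ \hline
 \text{arrow carrying the positive hook}&2\to3&1\to2&0\to1&5\to0\\
 \text{arrow carrying the negative hook}&4\to3&5\to4&0\to5&1\to0
\end{array}
\]
The feet start together at $3$ and meet again at $0$, after passing
along opposite halves of the hexagon. Rotation by three steps
identifies $C_1^3$ with $C$. Under the sliding maps, the loop around
$Z_2$ has acquired one turn around $Z_1$, in agreement with
$\theta_1(x_2)=x_1x_2$.

\subsection{A grading group with torsion}

Proposition~\ref{prop:gradable} does not hold for arbitrary groups.

\begin{exm}
Let $\operatorname{char}\kk\ne2$. Take the quiver
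$1\rightrightarrows2\rightrightarrows3$, with arrows $a,b$ at each step
and relations $ab=ba=0$. The involution exchanging $a$ and $b$ defines
a $\Z/2$-grading. For
\[
 T=\bigl[1\xrightarrow{a}2\xrightarrow{b}3\bigr],
\]
the endomorphism complex is $\kk^3\to\kk^4\to\kk^2$, and both
differentials have rank two. Thus $\Hom(T,T[1])=0$. A graded complex is
isomorphic to its image under the involution. The image of $T$ is
$[1\xrightarrow{b}2\xrightarrow{a}3]$, and these two minimal complexes
are not isomorphic. Hence $T$ admits no $\Z/2$-grading.
\end{exm}

\end{document}
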